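\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[pdfborder={0 0 0}]{hyperref}

\newcommand{\mC}{{\mathbb C}}
\newcommand{\mF}{{\mathbb F}}
\newcommand{\mQ}{{\mathbb Q}}
\newcommand{\mZ}{{\mathbb Z}}
\newcommand{\Gc}{{\mathcal G}}
\newcommand{\Lc}{{\mathcal L}}
\newcommand{\Pc}{{\mathcal P}}
\newcommand{\Wc}{{\mathcal W}}
\newcommand{\iso}{\cong}
\newcommand{\td}[1]{\langle #1\rangle}
\newcommand{\dslash}{/\!\!/}
\DeclareMathOperator{\Hom}{Hom}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rk}[equation]{Remark}
\newtheorem{eg}[equation]{Example}
\newtheorem{construction}[equation]{Construction}

\begin{document}

\title[Steenrod's problem, stacks, and torus actions]
{Steenrod's problem, stacks,\\ and orbit spaces of torus actions}
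\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Thom showed that not every integral homology class comes from a closed manifold.
We show that every class comes from a closed smooth stack: it is the image of the
fundamental class of the orbit space of a smooth torus action on a closed manifold.
For each class, the least possible dimension of the isotropy groups equals its
Conner--Smith filtration. In dimension $n$, a torus of dimension
$\lfloor\log_3(n+2)\rfloor-1$ always suffices, and this is optimal.
No single compact Lie group works in all dimensions.

We also show that a singular manifold is null-homologous if and only if it bounds
such an orbit space. As a consequence, every compact oriented stratified
pseudomanifold has a resolution of singularities by a smooth stack.
\end{abstract}

\maketitle

\section*{Introduction}

This article solves Steenrod's realization problem for orbit spaces of torus
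actions. We show that they represent all integral homology classes, and we determine
exactly how much isotropy is needed to represent a given class.

We first explain the question. Steenrod asked whether every class in $H_n(Y;\mZ)$ is
the image of the fundamental class of a closed oriented manifold \cite{eilenberg}.
Thom \cite{thom} found that this fails from dimension $7$ on, so geometric models for
integral homology have to admit singular cycles. Stacks suggest a way to keep the
cycles smooth. If a compact Lie group $G$ acts on a closed manifold $M$, then the
orbit space $M/G$ is usually singular, but the stack $M\dslash G$ is a smooth object.
Gepner and Henriques \cite{gepner-henriques} and Schwede \cite{schwede} have made such
stacks part of homotopy theory; in Schwede's model, $M\dslash G$ becomes the space
$\Lc\times_G M$ with an action of the `universal compact Lie group' $\Lc$.
That work provides stacks with cohomology theories. We ask in the opposite direction
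how much of the homology of an ordinary space $Y$ can be seen by mapping closed smooth
stacks into it. A map $M\dslash G\to Y$ is the same as a map $M/G\to Y$, so this is
a question about fundamental classes of orbit spaces.

The closest earlier work concerns finite isotropy groups. Pardon \cite{pardon}
identified bordism theories of orbifolds in terms of global homotopy theory, and
Schmaltz \cite{schmaltz} studied a rational Steenrod problem for orbifolds.
Abouzaid and Bai \cite{abouzaid-bai} showed that stably complex orbifolds can be
resolved by manifolds, so these do not overcome Thom's obstructions.
The situation changes completely when isotropy groups of positive dimension are allowed.

\smallskip

We now go through the results. In Section~\ref{sec:cycles} we define {\em $G$-cycles}:
closed, suitably oriented $G$-manifolds whose non-free orbits have codimension at
least two in the orbit space. The orbit space of a $G$-cycle has an integral
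fundamental class.

Section~\ref{sec:obstruction} provides the obstructions. For every odd prime $p$,
homology has a filtration, due to Conner and Smith \cite{conner-smith}, whose lowest
stage consists of the classes that come from manifolds. Theorem~\ref{thm:obstruction}
says that a $G$-cycle with isotropy groups of rank at most $r$ only represents
classes of filtration at most $r$. This holds at all odd primes if $G$ is a torus, and at
all but finitely many primes for an arbitrary compact Lie group. It follows that no
fixed compact Lie group represents all homology classes (Corollary~\ref{cor:no single}).

Section~\ref{sec:realization} proves that for tori there are no other obstructions.
The main result, Theorem~\ref{thm:main}, says that a class has filtration at most $r$
at all odd primes if and only if it is represented by an action of the
$r$-dimensional torus, which can be chosen to have connected isotropy groups.
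Theorem~\ref{thm:optimal} deduces that every $n$-dimensional class is represented by
an action of a torus of dimension
\[ r\ =\ \lfloor\log_3(n+2)\rfloor-1\ , \]
and that no smaller bound on the dimension of the isotropy groups will do.
So Thom's counterexample is the first in an infinite sequence:
\[ \begin{array}{l|ccccc}
\text{dimension of the torus} & 0 & 1 & 2 & 3 & r\\ \hline
\text{first dimension in which it fails} & 7 & 25 & 79 & 241 & 3^{r+2}-2
\end{array} \]
In Section~\ref{sec:resolution} we show that a singular manifold is null-homologous
if and only if it bounds the orbit space of a torus action (Theorem~\ref{thm:bounds}),
and we derive the resolution of singularities (Corollary~\ref{cor:resolution}).
The appendix contains the piece of unstable homotopy theory that makes the dimension
bound sharp.

Several ideas in the proofs come from elsewhere. Sullivan \cite{sullivan} and
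Baas \cite{baas} represented homology classes by manifolds whose singularities are
products of cones on generators of the bordism ring. The cone on $\mC P^m$ is a circle
quotient, so their theory makes a positive answer plausible, and it is the starting
point of our construction. We turn their cycles into closed manifolds with a global
torus action by Lerman's cutting construction \cite{lerman}.
F\"uhring \cite{fuehring} used Baas--Sullivan theory in a related way to describe
null-homologous manifolds away from $2$. The parity argument in
Section~\ref{sec:obstruction} is modeled on the one of Hamrick and
Ossa \cite{hamrick-ossa} for unitary bordism of torus actions, and the appendix rests on
Wilson's splitting theorem \cite{wilson}.

\section{Orbit spaces as cycles}\label{sec:cycles}

In this section we specify the group actions whose orbit spaces serve as cycles.
All manifolds and actions are smooth, all spaces have the homotopy type of
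CW-complexes, and $\Omega_*$ denotes oriented bordism.

Let $G$ be a compact Lie group with Lie algebra $\mathfrak g$, and $M$ a $G$-manifold.
The {\em slice type} of a point is the pair $(K,V)$, where $K$ is its isotropy group
and $V$ is the complement of the $K$-fixed subspace in the normal space to its orbit.
The corresponding orbit type stratum of $M/G$ has dimension
$(\dim M-\dim G)-(\dim V-\dim K)$.

\begin{defn}\label{def:chain}
An $n$-dimensional {\em $G$-chain} is a compact $G$-manifold $M$ of dimension
$n+\dim G$, together with a $G$-invariant orientation of the vector bundle
$TM\oplus\mathfrak g$, such that
\begin{itemize}
\item $G$ acts freely on a dense subset of $M$, and
\item $\dim V-\dim K\geq 2$ for every slice type $(K,V)$ of $M$ with $K\neq 1$.
\end{itemize}
A {\em $G$-cycle} is a $G$-chain with empty boundary. The {\em isotropy rank} of $M$
is the largest rank of an isotropy group.
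\end{defn}

The boundary of a $G$-chain is a $G$-cycle. The isotropy rank, like the two conditions
in the definition, only depends on the stack $M\dslash G$.

\begin{construction}[Fundamental class]
Let $M$ be an $n$-dimensional $G$-chain. By Illman's theorem \cite{illman},
$M/G$ has a triangulation in which $\partial M/G$ and the set $D$ of non-free orbits
are subcomplexes. The complement of $D$ is an oriented $n$-manifold, so it defines
a class in $H_n(M/G,D\cup\partial M/G)$. Since $\dim D\leq n-2$, this class lifts
uniquely to the {\em fundamental class}
\[ [M/G]\ \in\ H_n(M/G,\partial M/G;\mZ)\ . \]
Its boundary is $[\partial M/G]$. A class $x\in H_n(Y;\mZ)$ is {\em represented} by a
$G$-cycle $M$ if $x=f_*[M/G]$ for some continuous map $f:M/G\to Y$.
\end{construction}

For a torus $T$ we fix an orientation of the Lie algebra, so that $T$-chains
are oriented manifolds. We write $T^r=(S^1)^r$.

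\begin{prop}\label{prop:torus chain}
Let $M$ be a compact oriented $T$-manifold such that $T$ acts effectively on every
component and no circle subgroup has a fixed component of codimension $2$.
Then $M$ is a $T$-chain.
\end{prop}
\begin{proof}
Since $T$ is abelian, the principal isotropy group is trivial and all slice
representations are faithful. They preserve orientation because $T$ is connected.
So if $(K,V)$ is a slice type with $K$ finite and non-trivial, then $\dim V\geq 2$.
If $K$ is infinite, we let $k$ be the number of non-trivial irreducible summands of
$V$ as a representation of the identity component $K^\circ$. Then $k\geq\dim K$, so
$\dim V-\dim K\geq 2k-\dim K\geq 1$. Equality throughout would force $\dim K=1$ and
$\dim V=2$, which we have excluded.
\end{proof}

\begin{eg}\label{eg:circle}
Let $N$ be a closed oriented manifold with a circle action that is non-trivial on
every component. Then $N\times D^2$, with the diagonal action, is an $S^1$-chain,
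because the fixed set has codimension at least $4$. The map
$(y,z)\mapsto(z^{-1}y,z)$ identifies its boundary with $N\times S^1$, with action on the
second factor only. So $N$ is the boundary of an orbit space, and every invariant map
from $N$ extends over this orbit space.
\end{eg}

\section{Isotropy rank and the Conner--Smith filtration}\label{sec:obstruction}

This section bounds the filtration of a $G$-cycle by its isotropy rank.
We fix an odd prime $p$ and localize all spectra and homology theories at $p$.
The spectrum $MSO$ is then a wedge of even suspensions of the Brown--Peterson spectrum
$BP$, and its coefficient ring $R$ is a polynomial ring on generators of even degree.

\begin{defn}
A map of spectra is a {\em ghost} if it induces the zero map in $\Omega_*$.
A homology class of a spectrum $Y$ has {\em filtration at most $r$} if it is
annihilated by every composite of $r+1$ ghosts with source $Y$. An integral homology
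class of a space has {\em $p$-filtration at most $r$} if this holds for its image in the
homology of the $p$-local suspension spectrum.
\end{defn}

This is the filtration of the Conner--Smith spectral sequence
$\operatorname{Tor}^R(\Omega_*(Y),\mZ_{(p)})\Rightarrow H_*(Y)$,
compare \cite{conner-smith}; we will only use the definition.
The next two propositions are versions of standard facts about ghosts,
see \cite{christensen}.

We call a spectrum {\em free} if it is a wedge of shifts of finite complexes with only
even cells. A {\em module theory} is a homology theory $h$ with a natural,
stable, associative and unital pairing $h_*(X)\otimes\Omega_*(Y)\to h_*(X\wedge Y)$.
All bordism theories below are module theories via cartesian product;
we define them on spaces and extend them to spectra in the usual way.

\begin{prop}\label{prop:ghost basics}
\begin{enumerate}[\em (i)]
\item Every spectrum $Y$ is part of a cofiber sequence $A\to Y\to Y'$ in which $A$ is
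free and the second map is a ghost.
\item If $h$ is a module theory whose coefficients are $R$-free, then ghosts induce
the zero map in $h$.
\item A transformation of module theories that is zero on coefficients is zero on all
free spectra.
\end{enumerate}
\end{prop}
\begin{proof}
(i) The spectrum $MSO$ is a union of finite complexes $X_k$ with even cells.
Every element of $\Omega_m(Y)$ comes from some $\pi_m(X_k\wedge Y)$, and so it is in the
image of a map $\Sigma^m DX_k\to Y$ from a shift of the Spanier--Whitehead dual.
We let $A$ be the wedge of all these.

For (ii) and (iii) we consider the map $h_*(S^0)\otimes_R\Omega_*(Y)\to h_*(Y)$.
In case (ii) it is a transformation of homology theories, and hence an isomorphism.
For arbitrary $h$ it is an isomorphism when $Y$ is a finite complex with even cells,
by induction over the cells, since the cell attachments induce short exact sequences of
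free $R$-modules. This proves (iii).
\end{proof}

\begin{prop}\label{prop:ghost lemma}
\begin{enumerate}[\em (i)]
\item Let $0=h^{-1}\to h^0\to\dots\to h^r\to H$ be transformations of homology theories.
Suppose there are natural exact sequences $h^{j-1}_*\to h^j_*\to g^j_*$ such that ghosts
induce the zero map in $g^j$, for $0\leq j\leq r$. Then all classes in the image of
$h^r_*(Y)\to H_*(Y)$ have filtration at most $r$.
\item Let $H=k^0\to k^1\to\dots\to k^{r+1}$ be transformations of homology theories, each
of which vanishes on free spectra. Then their composite annihilates all classes of
filtration at most $r$.
\end{enumerate}
\end{prop}
\begin{proof}
(i) A ghost takes every class in $h^j$ to a class in the image of $h^{j-1}$.

(ii) We choose cofiber sequences $A_j\to Y_j\to Y_{j+1}$ as in
Proposition~\ref{prop:ghost basics}, with $Y_0=Y$. If $x$ has filtration at most $r$,
then it vanishes in $k^0_*(Y_{r+1})$. So its image in $k^0_*(Y_r)$ comes from $A_r$, and
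thus vanishes in $k^1_*(Y_r)$. Repeating this step, we find that $x$ vanishes in
$k^{r+1}_*(Y_0)$.
\end{proof}

\begin{eg}\label{eg:high filtration}
We let $Y=B(\mZ/p)^{r+2}$. Its mod-$p$ cohomology is the tensor product of an exterior
algebra on classes $a_1,\dots,a_{r+2}$ and a polynomial algebra on their Bocksteins $z_i$.
The Milnor operations $Q_j$ are derivations with $Q_ja_i=z_i^{p^j}$ and $Q_jz_i=0$. So
\[ Q_0Q_1\cdots Q_{r+1}(a_1\cdots a_{r+2})\ =\ \pm\det\big(z_i^{p^j}\big)\ \neq\ 0\ . \]
We choose a mod-$p$ homology class that pairs non-trivially with this determinant,
and we let $x$ be its integral Bockstein. Then $x$ has dimension
$2(p+p^2+\dots+p^{r+1})+1$, and $Q_1\cdots Q_{r+1}$ does not annihilate its reduction
mod $p$. The operations $Q_j$ have odd degree, so they vanish on free spectra.
By Proposition~\ref{prop:ghost lemma}~(ii), $x$ does not have $p$-filtration at most $r$.
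Products with spheres give such classes in all higher dimensions.
\end{eg}

\begin{defn}
The odd prime $p$ is {\em good} for a compact Lie group $G$ if for every closed subgroup
$K$, the Weyl group $N_GK/K$ has a component group of order prime to $p$, and its
identity component has no $p$-torsion in integral homology.
\end{defn}

Every odd prime is good for a torus. For any $G$, all but finitely many primes are good.
Indeed, tom Dieck \cite{tomDieck} has shown that the orders of the component groups of
the $N_GK/K$ are bounded in terms of $G$. Moreover, a connected compact Lie group is
homeomorphic to the product of a torus and a semisimple group, and only finitely many
semisimple groups have dimension at most $\dim G$.

A {\em family} is a set of closed subgroups of $G$ that is stable under conjugation and
passage to subgroups. For families $\Gc'\subseteq\Gc$ we let $\Omega^G_n[\Gc,\Gc'](Y)$ be
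the bordism group of $n$-dimensional $G$-chains with an invariant map to $Y$, whose isotropy
groups lie in $\Gc$, and on the boundary in $\Gc'$. As in \cite{conner-floyd}, these
groups form homology theories in $Y$, and every triple of families gives a long exact
sequence. The conditions of Definition~\ref{def:chain} do not affect the arguments,
because they only concern slice types, and transversality is only needed for invariant
real-valued functions.

\begin{prop}\label{prop:adjacent}
Let $p$ be good for $G$, and let $\Gc'\subset\Gc$ be families that differ by the
conjugacy class of one subgroup $K$. Then the coefficients of $\Omega^G_*[\Gc,\Gc']$ form
a free $R$-module, concentrated in degrees congruent to the rank of $K$ modulo~$2$.
\end{prop}
\begin{proof}
Let $M$ represent a class in this group. The points with isotropy group conjugate to $K$
form a closed submanifold of the interior, and $M$ is bordant to the disc bundle of its
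normal bundle $\nu$. The same applies to bordisms. We decompose the submanifold according
to the slice type $(K,V)$, taken up to conjugation by $N=N_GK$.

We fix one slice type, write $\rho:K\to O(V)$ for the action, and define
\[ W\ =\ \{(g,u)\in N\times O(V)\ :\ u\rho(k)u^{-1}=\rho(gkg^{-1})\text{ for all }k\in K\}
\ \big/\ \{(k,\rho(k))\ :\ k\in K\}\ . \]
This group acts freely on the manifold of pairs consisting of a point $y\in M^K$ and a
$K$-equivariant isometry $V\iso\nu_y$. The quotient is the stratum $Z$ of $M/G$ with this
slice type, and the disc bundle is recovered from the principal $W$-bundle over $Z$ as an
associated bundle. At $y$, the vector space $T_yM\oplus\mathfrak g$ is the sum of two
copies of $\mathfrak g/\mathfrak k$ and of $\mathfrak k\oplus V\oplus TZ$,
where $\mathfrak k$ is the Lie algebra of $K$. So the orientation amounts to an orientation
of $Z$ twisted by the character $w:W\to\{\pm1\}$ given by the determinant on
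$\mathfrak k\oplus V$. Hence $\Omega^G_n[\Gc,\Gc']$ is the direct sum, over the slice
types $(K,V)$ that occur in $G$-chains, of the $w$-twisted oriented bordism groups of $BW$
in degree $n-\dim V+\dim K$.

For this proof, we call a compact Lie group $L$ {\em even} if $H_*(BL;E)$ is degreewise
finitely generated free over $\mZ_{(p)}$ and concentrated in even degrees, for every
$\pi_0L$-module $E$ that is finitely generated free over $\mZ_{(p)}$. If $L^\circ$ has no
$p$-torsion in homology, then $H^*(BL^\circ;\mZ_{(p)})$ is polynomial on even
generators \cite{borel}. If in addition $|\pi_0L|$ is prime to $p$, then $L$ is even, by a
transfer argument. Extensions of even groups are even, by the Serre spectral sequence.

The group $W$ is an extension of a finite index subgroup of $N/K$ by the centralizer of
$K$ in $O(V)$. The former is even because $p$ is good. The latter is even because it is a
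product of orthogonal, unitary and symplectic groups. So $W$ is even. The twisted
Atiyah--Hirzebruch spectral sequence thus collapses, and the twisted bordism of $BW$ is a
free $R$-module in even degrees.

The element $(1,-\mathrm{Id})$ is central in $W$, and $w$ takes it to $(-1)^{\dim V}$.
So the twisted homology vanishes if $\dim V$ is odd. All non-zero groups thus lie
in degrees congruent to $\dim K$, which has the same parity as the rank of $K$.
\end{proof}

\begin{theorem}\label{thm:obstruction}
Let $G$ be a compact Lie group and $p$ an odd prime that is good for $G$.
Every homology class represented by a $G$-cycle of isotropy rank at most $r$ has
$p$-filtration at most $r$.
\end{theorem}
\begin{proof}
We let $\Gc_j$ be the family of subgroups of rank at most $j$, and we set
$h^j=\Omega^G[\Gc_j,\emptyset]$ and $g^j=\Omega^G[\Gc_j,\Gc_{j-1}]$.
Fundamental classes define a transformation of homology theories $h^r\to H$.
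By Propositions~\ref{prop:ghost basics}~(ii) and \ref{prop:ghost lemma}~(i) it suffices
to show that the coefficients of $g^j$ are $R$-free.

We well-order the conjugacy classes of subgroups of rank $j$, first by dimension and then
by the number of components. Adjoining them to $\Gc_{j-1}$ in this order gives a
transfinite sequence of families $\Gc$ that ends with $\Gc_j$. We claim that the
coefficients of each $\Omega^G[\Gc,\Gc_{j-1}]$ lie in degrees congruent to $j$ modulo~$2$.
At a successor stage this follows from Proposition~\ref{prop:adjacent}, which also shows
that the long exact sequence breaks up into short exact sequences with free quotients.
At a limit stage the groups are the colimit of the previous ones, because a compact
$G$-manifold has finitely many orbit types. So the claim holds, and the coefficients of
$g^j$ are the direct sum of these free quotients.
\end{proof}

Example~\ref{eg:high filtration}, for a good prime and for $r$ the rank of $G$, now gives:

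\begin{cor}\label{cor:no single}
For every compact Lie group $G$ there is an integral homology class of a space that is not
represented by any $G$-cycle.
\end{cor}

\section{Realization by torus actions}\label{sec:realization}

In this section we prove the converse of Theorem~\ref{thm:obstruction} for tori.
We first translate the filtration into the depth of Baas--Sullivan singularities,
and then trade $r$ layers of singularities for an action of $T^r$.

Modulo torsion, $\Omega_*$ is a polynomial ring $\mZ[P_1,P_2,\dots]$ with $\dim P_i=4i$,
and it has no odd torsion. Each $P_i$ can be chosen as a disjoint union of suitably oriented
complex projective spaces and Milnor hypersurfaces
\[ \{x_0y_0+\dots+x_ay_a=0\}\ \subset\ \mC P^a\times\mC P^b\ ,\qquad 2\leq a\leq b\ , \]
see \cite[Ch.\,IX]{stong}. We let $z\in S^1$ act on a projective space by multiplying $x_0$
by $z$, and on a hypersurface by multiplying $x_0$ by $z$ and $y_0$ by $z^{-1}$.
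This gives every $P_i$ a circle action that is non-trivial on each component and
{\em semifree}, that is, free outside the fixed set. For a finite set $I$ of positive
integers we write $P_I=\prod_{i\in I}P_i$.

We recall manifolds with singularities from \cite{baas}, see also \cite[Sec.\,2]{hanke}.
A {\em $\Pc$-manifold} is a compact oriented manifold with corners $A$, with faces
$\partial_0A,\partial_1A,\dots$, almost all empty, and with compatible decompositions
\[ \partial_IA\ =\ \bigcap\nolimits_{i\in I}\partial_iA\ \iso\ A(I)\times P_I\ . \]
The face $\partial_0A$ is regarded as the boundary. Maps from $A$ to a space are required
to factor through $A(I)$ on $\partial_IA$. We say that $A$ has {\em depth at most $r$} if
$\partial_IA$ is empty whenever $|I|>r$.

We can choose compatible collars $U_i\iso\partial_iA\times[0,1)$ for $i\geq1$, so that
\[ U_I\ =\ \bigcap\nolimits_{i\in I}U_i\ \iso\ A(I)\times P_I\times[0,1)^I\ , \]
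and we can deform any map $f:A\to Y$ so that it factors through $A(I)$ on $U_I$.
We let $\rho_i:A\to[0,1]$ be the collar coordinate, extended by $1$ outside $U_i$.
The circle action on $P_i$ gives a circle action on $U_i$. These actions commute on
overlaps, and they preserve $f$ and all functions $\rho_j$.

Let $\hat A$ be obtained from $A$ by collapsing the factor $P_i$ over $\{\rho_i\leq1/2\}$,
for all $i$. The image $D$ of these sets has codimension at least $4$ in $\hat A$, and its
complement is an oriented manifold. So if $\partial_0A$ is empty, then $\hat A$ has a
fundamental class, and we say that $(A,f)$ represents $f_*[\hat A]$.

\begin{prop}\label{prop:depth}
Let $p$ be an odd prime and $x\in H_n(Y;\mZ)$ a class of $p$-filtration at most $r$.
Then a multiple of $x$ by an integer prime to $p$ is represented by a $\Pc$-manifold of
depth at most $r$.
\end{prop}
\begin{proof}
We localize at $p$. For $-1\leq a\leq b\leq\infty$ we let $\Omega^{b,a}$ be the bordism
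theory of $\Pc$-manifolds of depth at most $b$ whose boundary has depth at most $a$;
depth $-1$ means empty. These are module theories, and there is a long exact sequence
for every triple of indices. Taking the deepest corners $A(I)$ defines an isomorphism
\[ \Omega^{j,j-1}_n(Y)\ \iso\ \bigoplus\nolimits_{|I|=j}\ \Omega_{n-j-\dim P_I}(Y)\ . \]
The inverse takes a manifold $Z$ in the summand $I$ to $Z\times P_I\times\Delta^I$, where
$\Delta^I$ is the simplex given by $t_i\geq0$ and $\sum t_i\leq1$; its faces are $\{t_i=0\}$
and its boundary is $\{\sum t_i=1\}$. This is indeed an inverse, because $A$ is bordant to
a collar neighborhood of its deepest corners, the complement having depth less than $j$.

The deepest corners of the boundary of $Z\times P_I\times\Delta^I$ lie over the vertices
$t_i=1$. So the connecting homomorphism takes $[Z]$ in the summand $I$ to the alternating
sum of the classes $[Z\times P_i]$ in the summands $I\setminus\{i\}$.
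For $Y$ a point, the groups $\Omega^{j,j-1}_*$ thus form the Koszul complex of the regular
sequence $P_1,P_2,\dots$ in $R$, which is a resolution of $\mZ_{(p)}$.

We set $k^j=\Omega^{\infty,j-1}$. The depth filtration gives a spectral sequence for the
coefficients of $k^j$ whose first page is the part of the Koszul complex in homological
degrees $\geq j$. Its homology is concentrated in degree $j$. For $j=0$ we recover the
theorem of Baas that the fundamental class defines an isomorphism $k^0\iso H$.
For all $j\geq0$ we see that $\Omega^{j,j-1}\to k^j$ is surjective on coefficients, so
that $k^j\to k^{j+1}$ is zero on coefficients.
By Propositions~\ref{prop:ghost basics}~(iii) and \ref{prop:ghost lemma}~(ii), $x$ vanishes
in $k^{r+1}_n(Y)=\Omega^{\infty,r}_n(Y)$. So $x$ comes from $\Omega^{r,-1}_n(Y)$.
\end{proof}

\begin{construction}[Torus actions from singularities]\label{con:cut}
Let $A$ be an $n$-dimensional $\Pc$-manifold of depth at most $r$ whose boundary
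$\partial_0A$ does not meet the other faces. We choose the collars $U_i$ disjoint from
$\partial_0A$. We will define a $T^r$-manifold $M(A)$ with boundary $\partial_0A\times T^r$.
The idea is to truncate all corners of $A$, so that the new faces can be sorted into
$r$ classes, and to assign one circle to each class.

We set $\epsilon_k=3^{k-r-1}$. In the following, $S$ ranges over the sets of positive
integers with $1\leq|S|\leq r$. We define
\[ h_S\ =\ \sum\nolimits_{i\in S}\rho_i-\epsilon_{|S|}\qquad\text{and}\qquad
A'\ =\ \{a\in A\ :\ h_S(a)\geq0\text{ for all }S\}\ . \]
Then $A'$ is compact and disjoint from $\partial_iA$ for $i\geq1$.
We call $S$ {\em active} at $a\in A'$ if $h_S(a)=0$. In that case $\rho_i(a)\leq1/3$ for all
$i\in S$, and in particular $a\in U_S$. We write $\lambda_S$ for the circle action on $U_S$
given by the diagonal action on $P_S$.

The active sets at any point form a chain under inclusion. Indeed, suppose that $S$ and
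$S'$ are active at $a$ and neither contains the other. Then $a\in U_{S\cup S'}$, so
$|S\cup S'|\leq r$, and we obtain the contradiction
\[ \epsilon_{|S\cup S'|}\ \leq\ \sum\nolimits_{i\in S\cup S'}\rho_i(a)\ \leq\
\epsilon_{|S|}+\epsilon_{|S'|}\ \leq\ \tfrac23\,\epsilon_{|S\cup S'|}\ . \]

We let $e_k:S^1\to T^r$ be the inclusion of the $k$-th factor. We define $M(A)$ as the
quotient of $A'\times T^r$ by the relations
\[ (a,t)\ \sim\ \big(\lambda_S(z)a,\ e_{|S|}(z)^{-1}t\big)
\qquad\text{for $S$ active at $a$ and $z\in S^1$.} \]
This is a compact Hausdorff space, and $T^r$ acts by translation in the second coordinate.

To define the smooth structure we let $c$ be a chain of sets, possibly empty, with union
$I$. We let $V_c$ be the set of points in $U_I$ at which $h_S>0$ for all $S\notin c$, and
we put
\begin{equation}\label{eq:chart}
M_c\ =\ \{(a,t,w)\in V_c\times T^r\times\mC^c\ :\ h_S(a)=|w_S|^2\text{ for all }S\in c\}
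\ \big/\ (S^1)^c\ .
\end{equation}
Here the circle indexed by $S$ acts by $\lambda_S(z)$ on $a$, by $e_{|S|}(z)^{-1}$ on $t$,
and by multiplication by $z$ on $w_S$. The differentials of the functions $h_S$ for
$S\in c$ are linearly independent. The action is free, because the sets in $c$ have
different cardinalities. So $M_c$ is a smooth $T^r$-manifold.
By normalizing $w_S\geq0$ we identify $M_c$ with an open subset of $M(A)$, and these
subsets cover $M(A)$. On the intersection of $M_c$ and $M_{c'}$, the coordinates $w_S$ for
$S\notin c\cap c'$ are non-zero, so normalizing them is smooth. Hence both smooth
structures agree there with that of $M_{c\cap c'}$.

The open subset $M_\emptyset=V_\emptyset\times T^r$ is oriented. Its complement is a union
of submanifolds of codimension $2$, so the orientation extends to $M(A)$.
\end{construction}

\begin{prop}\label{prop:cut}
The manifold $M(A)$ is a $T^r$-chain with connected isotropy groups.
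Every map $f:A\to Y$ as above induces a map $M(A)/T^r\to Y$.
If $\partial_0A$ is empty, then this map represents the same homology class as $(A,f)$.
\end{prop}
\begin{proof}
The action is free on the dense subset $M_\emptyset$. We consider a point whose active sets
form a chain $c$ with union $I$. In \eqref{eq:chart} we can use the $(S^1)^c$-action to
make the coordinates $t_{|S|}$ for $S\in c$ equal to $1$. Since the functions $h_S$ do not
depend on the $P_I$-coordinate, we obtain an equivariant decomposition
\[ M_c\ \iso\ P_I\times M'_c\times T^{r-|c|}\ . \]
The circles not indexed by $c$ act freely on the last factor. An element $z\in(S^1)^c$
acts on $M'_c$ by multiplying each $w_S$ by $z_S$, and on $P_i$ through the character
\[ \chi_i(z)\ =\ \prod\nolimits_{i\in S\in c}z_S\ . \]
Because $c$ is a chain, the distinct characters among the $\chi_i$ form a basis of the
character group of $(S^1)^c$. At our point all $w_S$ vanish. As the actions on the $P_i$ are
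semifree, the isotropy group is the common kernel of some of the $\chi_i$, and hence connected.

Now let $C$ be a circle in this isotropy group. We let $S$ be the largest set in $c$ such
that $z_S$ is non-trivial on $C$, and we choose an element $i\in S$ that lies in no smaller
set of $c$. Then $\chi_i=z_S$ on $C$. So $C$ acts non-trivially on the coordinate $w_S$ and on
every component of $P_i$, and its fixed set has codimension at least $4$.
By Proposition~\ref{prop:torus chain}, $M(A)$ is a $T^r$-chain.

The orbit space is the quotient of $A'$ by the actions $\lambda_S$ of the active sets.
So the inclusion $A'\to A$ induces a map $M(A)/T^r\to\hat A$, which we compose with $f$.
This map is an orientation preserving homeomorphism over $\hat A\setminus D$.
Since $H_n(\hat A)\to H_n(\hat A,D)$ is injective, it preserves fundamental classes.
\end{proof}

We can now prove the main result.

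\begin{theorem}\label{thm:main}
For every space $Y$, every class $x\in H_n(Y;\mZ)$ and every $r\geq0$, the following
conditions are equivalent.
\begin{enumerate}[\em (a)]
\item The class $x$ is represented by a $T^r$-cycle with connected isotropy groups.
\item For some torus $T$, the class $x$ is represented by a $T$-cycle whose isotropy
groups have dimension at most $r$.
\item The class $x$ has $p$-filtration at most $r$ for every odd prime $p$.
\end{enumerate}
\end{theorem}
\begin{proof}
Clearly (a) implies (b), and (b) implies (c) by Theorem~\ref{thm:obstruction}.
Now we assume (c). The integers $m$ such that $mx$ satisfies (a) form an ideal, since we can
take disjoint unions and reverse orientations. By Thom's theorem \cite{thom}, an odd multiple
of $x$ is represented by a closed oriented manifold $N$, and hence by the $T^r$-cycle
$N\times T^r$. For every odd prime $p$, the ideal contains an integer prime to $p$, by
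Propositions~\ref{prop:depth} and \ref{prop:cut}. So the ideal contains $1$.
\end{proof}

\begin{theorem}\label{thm:optimal}
Let $n\geq1$ and $r=\lfloor\log_3(n+2)\rfloor-1$. Every $n$-dimensional integral homology
class of every space is represented by a $T^r$-cycle with connected isotropy groups.
If $r\geq1$, there is an $n$-dimensional class that is not represented by any cycle
for any torus with isotropy groups of dimension less than $r$.
\end{theorem}
\begin{proof}
The number $r$ is characterized by $3^{r+1}-2\leq n\leq3^{r+2}-3$. For every odd prime $p$,
\[ n\ \leq\ 3^{r+2}-3\ \leq\ 2(p+p^2+\dots+p^{r+1})\ . \]
So all $n$-dimensional classes have $p$-filtration at most $r$, by
Proposition~\ref{prop:filtration bound} below, and Theorem~\ref{thm:main} gives the first
claim. For $r\geq 1$, Example~\ref{eg:high filtration} provides classes that do not have
$3$-filtration at most $r-1$ in all dimensions from $2(3+\dots+3^r)+1=3^{r+1}-2$ on.
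Theorem~\ref{thm:main} gives the second claim.
\end{proof}

\begin{rk}
For an invariant Riemannian metric on $M$, the components of $M/T$ are Alexandrov spaces
with curvature bounded below \cite[\S4]{bgp}. So every integral homology class is
represented by a compact oriented Alexandrov space without boundary.
\end{rk}

\begin{rk}
We do not know whether Theorem~\ref{thm:obstruction} holds at the odd primes that are not
good for $G$. If it does, then condition (b) of Theorem~\ref{thm:main} can be stated for
all compact Lie groups, with rank in place of dimension.
\end{rk}

\section{Null-homologies and resolution of singularities}\label{sec:resolution}

So far we have represented homology classes. In this section we show that orbit spaces
also account for all homologies between manifolds. At odd primes this follows from
Construction~\ref{con:cut}; the prime $2$ needs a separate argument.

\begin{theorem}\label{thm:bounds}
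Let $N$ be a closed oriented $n$-manifold and $f:N\to Y$ a continuous map. Then $f_*[N]=0$
in $H_n(Y;\mZ)$ if and only if there are a torus $T$ and a $T$-chain $M$ with
$\partial M=N\times T$ such that $f$ extends to $M/T$.
\end{theorem}
\begin{proof}
The fundamental class of $M/T$ shows that the condition is sufficient.
The condition only depends on the bordism class of $(N,f)$, and the classes that satisfy it
form a subgroup $J$ of $\Omega_n(Y)$; to add two chains we first multiply them by tori so that
the same group acts on both. We must show that $J$ contains the kernel of
$\Omega_n(Y)\to H_n(Y;\mZ)$, and it suffices to do this locally at every prime.

At an odd prime $p$, bordism of $\Pc$-manifolds is ordinary homology. So a multiple of
$(N,f)$ by an integer prime to $p$ is the boundary of a $\Pc$-manifold $A$ over $Y$.
Then $M(A)$ is the desired chain, by Proposition~\ref{prop:cut}.

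Now we localize at $2$ and assume that $Y$ is a CW-complex. We use the following facts
from \cite{wall} and \cite[Ch.\,VIII, IX]{stong}.
\begin{itemize}
\item The spectrum $MSO$ splits as a wedge of Eilenberg--MacLane spectra.
So the skeleton filtration of $\Omega_n(Y)$ has the quotients $H_a(Y;\Omega_{n-a})$.
\item Bordism with $\mZ/2$-coefficients is Wall's theory $\Wc_*$ of closed manifolds $X$
with a map $g_X:X\to S^1$ and an isomorphism between the orientation bundle and the pullback of
the M\"obius bundle. Products are formed by multiplying the maps to $S^1$.
\item The torsion subgroup of $\Omega_b$ is annihilated by $2$. It consists of the
classes $\partial X$ for $X\in\Wc_{b+1}$, where $\partial X$ is a regular fiber of $g_X$.
\item The ring $\Wc_*$ is generated by the spaces $\mC P^{2^j}$ for $j\geq1$, by Dold
manifolds $S^m\times_{\mZ/2}\mC P^k$ with $m$ odd and $k\geq2$ even, and by the mapping tori
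of the involutions of these Dold manifolds induced by a reflection of $S^m$. The map to $S^1$
is constant in the first two cases, and the projection in the third.
\end{itemize}
The action of $SO(2)\subset O(k+1)$ on $\mC P^k$ commutes with complex conjugation.
So every class in $\Wc_{b+1}$, for $b\geq 0$, contains a manifold $X$ with a circle action that
is non-trivial on each component and preserves $g_X$.

The kernel in question consists of the classes that come from the $(n-1)$-skeleton.
By induction over the skeleta, it suffices to show for $a+b=n$ and $b>0$ that
$H_a(Y;\Omega_b)$ is generated by classes of manifolds that map to the $a$-skeleton and lie
in $J$. This group is generated by elements of two kinds.

The first kind is $z\otimes[P]$, where $z\in H_a(Y;\mZ_{(2)})$ and $P$ is a monomial in the
$P_i$. We may assume that $z$ is represented by an oriented manifold $Z$ that maps to the
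$a$-skeleton. Then $Z\times P$ represents our element. It lies in $J$ by
Example~\ref{eg:circle}, for the circle action on one factor of $P$.

The second kind is $z\otimes[\partial X]$, where $z\in H_a(Y;\mZ/2)$ and $X$ is as above.
We represent $z$ by an element $Z$ of $\Wc_a(Y)$ that maps to the $a$-skeleton, and we let
$V=\partial(Z\times X)$, mapped to $Y$ through $Z$. Over a generic point of an $a$-cell,
$V$ has one regular fiber of $g_X$ for every point of $Z$. So $V$ represents
$z\otimes[\partial X]$. The circle action on $X$ preserves $V$ and its map to $Y$.
The fixed set in $Z\times X$ has codimension at least $2$, so it contains no component of the
hypersurface $V$. Hence $V$ lies in $J$, again by Example~\ref{eg:circle}.
\end{proof}

A compact oriented smoothly stratified pseudomanifold $X$ of dimension $n$ is the union
of a compact oriented $n$-manifold $X_0$ and the mapping cylinder of a map
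$\partial X_0\to D$, where the singular set $D$ is a polyhedron of dimension at most $n-2$.
This is the only property that we use.

\begin{cor}[Resolution of singularities]\label{cor:resolution}
For every such $X$ there are a torus $T$, a $T$-cycle $M$ and a continuous map
$\pi:M/T\to X$ of degree one such that $T$ acts freely over $X\setminus D$, and $\pi$ is a
diffeomorphism over $X\setminus D$.
\end{cor}
\begin{proof}
Since $H_{n-1}(D;\mZ)=0$, Theorem~\ref{thm:bounds} provides a $T$-chain $M'$ with
boundary $-\partial X_0\times T$ and an extension $M'/T\to D$ of the attaching map.
We let $M$ be the union of $M'$ and $(X_0\cup\partial X_0\times[0,1])\times T$.
The map $\pi$ sends the collar onto the mapping cylinder and $M'/T$ to $D$.
\end{proof}

\appendix
\section{The filtration in low dimensions}

This appendix bounds the filtration of a class in terms of its dimension.
Here it matters that we deal with spaces; for connective spectra the bound is weaker.
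We fix an odd prime $p$ and an integer $s\geq1$, and we work with $p$-local $MU$-modules.
All smash products in this appendix are formed over $MU$.

The spectra $BP$, $B=BP\td{s}$ and $H=H\mZ_{(p)}$ are quotients of $MU$ by regular
sequences, with $\pi_*B=\mZ_{(p)}[v_1,\dots,v_s]$ and $|v_i|=2p^i-2$. The module $B$ has a
unital product $B\wedge B\to B$, see \cite[V.4]{EKMM}. We let
$\kappa=MU/v_1\wedge\dots\wedge MU/v_s$ be the Koszul complex, so that
$B\wedge\kappa\simeq H$. The inclusion of the bottom cell and the projection to the top cell
are maps
\[ \iota:MU\to\kappa\qquad\text{and}\qquad\delta:\kappa\to\Sigma^dMU\ ,\qquad
\text{where }d=2(p+\dots+p^s)-s\ . \]
The dual of $\kappa$ is $\Sigma^{-d}\kappa$, and $\delta$ is dual to $\pm\iota$.

Wilson's splitting theorem \cite{wilson}, see also \cite{boardman-wilson}, says that for every
space $Z$ the map $BP^k(Z)\to BP\td{s-1}^k(Z)$ is surjective for $k\leq2(1+p+\dots+p^{s-1})$.
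This map factors through $B^k(Z)$. So the cofiber sequence
$\Sigma^{|v_s|}B\to B\to BP\td{s-1}$ shows that
\begin{equation}\label{eq:wilson}
\text{multiplication by $v_s$ is injective on $B^m(Z)$ for $m\leq d+s+1$.}
\end{equation}
We transfer this to homology by Gorenstein duality for $B$, compare \cite{greenlees-meier}.

\begin{prop}\label{prop:delta vanishes}
For every space $Y$ and every $t\leq s$, the map $\delta_*:H_{t+d}(Y)\to B_t(Y)$ is zero.
\end{prop}
\begin{proof}
We may assume $t\geq0$. We let $IB$ be the Brown--Comenetz dual of $B$, so that
$IB^t(Y)=\Hom(B_t(Y),\mZ/p^\infty)$. Under the self-duality of $\kappa$, the dual of
$\delta_*$ is induced, up to sign, by $\iota:IB\to IB\wedge\kappa$.
So we must show that $\iota_*\varphi=0$ for all $\varphi\in IB^t(Y)$. It suffices to treat
the tautological class $\varphi$ on the representing space $Z=\Omega^\infty\Sigma^tIB$.
The homotopy groups of $Z$ are torsion, so $H^{t+d}(Z;\mQ)=0$.

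We let $\Gamma$ be the smash product of $B$ with the fibers of the maps $MU\to MU[a^{-1}]$
for $a=p,v_1,\dots,v_s$. Then $\pi_*\Gamma$ is the module
$\pi_*B/(p^\infty,v_1^\infty,\dots,v_s^\infty)$, shifted down by $s+1$.
Its top group is $\pi_{-d-1}\Gamma\iso\mZ/p^\infty$. The product of $B$ gives a homomorphism
\[ \pi_{-d-1}(B\wedge\Gamma)\ \to\ \pi_{-d-1}\Gamma\ \iso\ \mZ/p^\infty\ , \]
which is adjoint to a module map $\Sigma^{d+1}\Gamma\to IB$. On homotopy groups, this map
corresponds to the pairing that multiplies a polynomial with a fraction and takes the
coefficient of $(v_1\cdots v_s)^{-1}$. So it is an equivalence. We let
\[ \gamma\ :\ IB\ \simeq\ \Sigma^{d+1}\Gamma\ \to\ \Sigma^{d+1}B \]
be the resulting module map.

The groups $IB^k(Z)$ vanish for $k<0$, so $\varphi$ is annihilated by a power of $v_s$.
The same is then true for $\gamma_*\varphi\in B^{t+d+1}(Z)$, so $\gamma_*\varphi=0$
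by \eqref{eq:wilson}. Hence
\[ (\gamma\wedge\kappa)_*(\iota_*\varphi)\ =\ \iota_*(\gamma_*\varphi)\ =\ 0\ . \]
Since $\kappa[v_i^{-1}]$ is trivial for $1\leq i\leq s$, the module $\Gamma\wedge\kappa$ is the
fiber of $H\to H\mQ$, and so the fiber of $\gamma\wedge\kappa$ is $\Sigma^dH\mQ$.
As $H^{t+d}(Z;\mQ)=0$, we conclude that $\iota_*\varphi=0$.
\end{proof}

\begin{prop}\label{prop:filtration bound}
Let $Y$ be a space and $n\leq2(p+p^2+\dots+p^{r+1})$. Then every class in $H_n(Y;\mZ)$ has
$p$-filtration at most $r$.
\end{prop}
\begin{proof}
We take $s=r+1$, so that $n-d\leq s$. The fiber of $BP\to B$ has no homotopy below degree
$|v_{s+1}|>n+1$. So the vertical maps in the following commutative square are isomorphisms:
\[ \begin{array}{ccc}
(BP\wedge\kappa)_n(Y) & \xrightarrow{\ \delta_*\ } & BP_{n-d}(Y)\\
\downarrow & & \downarrow\\
H_n(Y) & \xrightarrow{\ \delta_*\ } & B_{n-d}(Y)
\end{array} \]
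The lower map is zero by Proposition~\ref{prop:delta vanishes}. So every class in $H_n(Y)$
lifts to the fiber of $BP\wedge\delta$. The Koszul filtration builds this fiber from $s=r+1$
layers, each a wedge of suspensions of $BP$. Ghosts induce the zero map in $BP$-homology,
because $BP$ is a retract of $MSO$. So Proposition~\ref{prop:ghost lemma}~(i) proves the claim.
\end{proof}

\end{document}
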